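\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\numberwithin{equation}{section}

\DeclareMathOperator{\Cdim}{\mathsf{Confdim}}
\DeclareMathOperator{\cd}{\mathsf{cd}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lead}{lead}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\mc{\mathcal}
\def\btwo{b^{(2)}_2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}

\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Subgroups and conformal dimension]{Subgroups of Cubulated Hyperbolic Groups of Conformal Dimension Less Than $4$}
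\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gersten proved that finitely presented subgroups of hyperbolic groups of cohomological dimension $2$ are hyperbolic, and Brady showed that this fails in dimension $3$. We prove that Gersten's conclusion holds in every cubulated hyperbolic group whose boundary has conformal dimension less than $4$. More precisely, a finitely generated subgroup of such a group is hyperbolic if and only if its second $\ell^2$-Betti number is finite, and in this statement the constant $4$ is optimal. Examples include sufficiently pinched Gromov--Thurston $4$-manifold groups. The proof combines a hyperbolicity criterion for subgroups of special groups with a Hanna Neumann inequality in degree two.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolicity does not pass to finitely presented subgroups in general. The basic positive result is due to Gersten.

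\begin{theorem}[Gersten]\cite[Theorem 5.4]{Ge96}\label{thm:Gersten}
In a hyperbolic group of cohomological dimension at most $2$, every subgroup of type $FP_2$ is hyperbolic.
\end{theorem}

Mart\'inez-Pedroza extended this theorem to relatively hyperbolic groups~\cite{MP17}, and there are versions over other rings~\cite{AM21,BKV}. All of them assume that a suitable cohomological dimension is at most $2$. This bound cannot be raised: Brady's hyperbolic group with a non-hyperbolic finitely presented subgroup is the fundamental group of a non-positively curved $3$-dimensional cube complex~\cite{Br99}. Italiano, Martelli and Migliorini later found non-hyperbolic subgroups of type $F$~\cite{IMM23}. Beyond dimension $2$, the conclusion of Theorem~\ref{thm:Gersten} is known for particular classes, such as hyperbolic $3$-manifold groups and some classes defined by local combinatorial conditions, see~\cite{HM14}.

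In this article we show that, for cubulated groups, there is a subgroup theorem governed by the conformal dimension of the boundary, and we find its exact range.

\begin{definition}
A group is \emph{cubulated} if it acts properly and cocompactly on a CAT$(0)$ cube complex. For a hyperbolic group $G$, the \emph{conformal dimension} $\Cdim(\partial G)$ is the infimum of the numbers $Q$ such that $\partial G$ has an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. It is taken to be $0$ if $G$ is elementary.
\end{definition}

We write $\btwo(H)\in[0,\infty]$ for the second $\ell^2$-Betti number of a group $H$.

\begin{theorem}\label{thm:main}
Let $G$ be a cubulated hyperbolic group with $\Cdim(\partial G)<4$. For a finitely generated subgroup $H\leq G$ the following are equivalent.
\begin{enumerate}
\item $H$ is hyperbolic.
\item $H$ is finitely presented.
\item $H$ is of type $FP_2$ over $\Q$.
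\item $\btwo(H)<\infty$.
\end{enumerate}
\end{theorem}

The groups in Theorem~\ref{thm:main} can have virtual cohomological dimension $3$ or $4$, and they need not be coherent. For example, the reflection group of the right-angled $120$-cell has conformal dimension $3$. It virtually maps onto $\Z$ with finitely generated kernel~\cite{JNW21}, and this kernel is not hyperbolic because the Euler characteristic of the group is non-zero. Theorem~\ref{thm:main} does not contain Theorem~\ref{thm:Gersten}, since $2$-dimensional groups can have large conformal dimension.

\begin{remark}[The constant $4$ is optimal]\label{rem:sharp}
Let $\Gamma$ be a cocompact arithmetic lattice of simplest type in $SO(5,1)$. It is cubulated~\cite{BW12}, it has conformal dimension $4$, and its $\ell^2$-Betti numbers vanish. By Agol's theorem~\cite{Ag13} and Fisher's fibering theorem~\cite[Theorem A]{Fi24}, it has a torsion-free finite index subgroup $H\rtimes\Z$ with $H$ of type $FP_2$ over $\Q$. If $H$ were hyperbolic, it would be a free product of free groups and surface groups~\cite{RS94}, and then $\cd(H\rtimes \Z)\leq 3$. Thus $H$ satisfies (3) and (4) but not (1). This argument does not decide whether $H$ is finitely presented.
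\end{remark}

\subsection{Applications to groups acting on CAT$(-1)$ spaces}

The limit set of a convex cocompact group of isometries of a proper CAT$(-1)$ space has an Ahlfors regular visual metric whose dimension is the critical exponent~\cite{Bo95}. This exponent is at most $3a$ for a closed $4$-manifold with curvature in $[-a^2,-1]$, by volume comparison. It is less than $4$ for a convex cocompact group of isometries of $\mathbb H^5$ that is not a lattice~\cite{Tu84}. We obtain the following.

\begin{corollary}\label{cor:cat}
The conclusion of Theorem~\ref{thm:main} holds for a cubulated group $G$ in each of these cases.
\begin{enumerate}
\item $G$ is a convex cocompact group of isometries of a proper CAT$(-1)$ space, with critical exponent less than $4$.
\item $G$ is the fundamental group of a closed Riemannian $4$-manifold with sectional curvature in $(-16/9,-1]$.
\item $G$ is a convex cocompact group of isometries of $\mathbb H^5$ and is not a lattice.
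\end{enumerate}
\end{corollary}

The second case includes the sufficiently pinched $4$-manifolds of Gromov and Thurston~\cite{GT87}, whose groups were cubulated by Giralt~\cite{Gi17}. By the third case, the conclusion of Theorem~\ref{thm:main} holds for every quasiconvex subgroup of infinite index in the lattice $\Gamma$ of Remark~\ref{rem:sharp}, although it fails for $\Gamma$ itself.

Our argument uses hyperplanes in an essential way, and it leaves the next question open.

\begin{question}
Does Theorem~\ref{thm:main} hold without the assumption that $G$ is cubulated?
\end{question}

\subsection{A criterion for hyperbolicity}

By a \emph{special hyperbolic group} we mean a hyperbolic group that is the fundamental group of a compact non-positively curved special cube complex~\cite{HW08}. The first ingredient of the proof has no hypothesis on dimension.

\begin{theorem}\label{thm:criterion}
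Let $H$ be a finitely generated subgroup of a special hyperbolic group $G$. Suppose that for every quasiconvex subgroup $K\leq G$,
\[ \sum_{HgK\in H\backslash G/K}\btwo(H\cap gKg^{-1})<\infty .\]
Then $H$ is hyperbolic.
\end{theorem}

To prove it, we fill each loop of $H$ by an infinite chain that stays close to $H$, and then cut this chain along hyperplanes until it lies in the convex hull of the loop. The result is a finite filling of linear size. The idea of deriving finiteness properties from dimensions over a skew field goes back to Jaikin-Zapirain and Linton~\cite{JL25}; see also~\cite{FLS}.

\subsection{The proof of Theorem~\ref{thm:main}}

The second ingredient is where the conformal dimension enters.

\begin{theorem}\label{thm:HN}
Let $G$ be a special hyperbolic group with $\Cdim(\partial G)<4$, and let $K\leq G$ be quasiconvex. There is a constant $C$ such that for every subgroup $H\leq G$,
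\[ \sum_{HgK\in H\backslash G/K}\btwo(H\cap gKg^{-1})\leq C\cdot\btwo(H).\]
\end{theorem}

\begin{remark}
The corresponding statement for first $\ell^2$-Betti numbers in a free group is a form of the Hanna Neumann inequality. Our proof borrows two ideas from that subject. One is to make the $\ell^2$-homology of $K$ inject into that of a finite index subgroup, as in the work of Antol\'in and Jaikin-Zapirain~\cite{AJ22} and of Fisher and Morales~\cite{FM}. The other is to count leading terms with respect to an invariant order, as in Mineyev's work~\cite{Mi12}. The analytic part uses the functions of Bourdon and Pajot~\cite{BP03}, and is related to Bourdon's vanishing theorem for $\ell^p$-cohomology~\cite{Bo16}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ hold for all groups. Assume (4). By Agol's theorem~\cite{Ag13}, $G$ has a special hyperbolic subgroup $G'$ of finite index, and $\partial G'=\partial G$. The group $H\cap G'$ is finitely generated and has finite $\btwo$. By Theorems~\ref{thm:HN} and~\ref{thm:criterion} it is hyperbolic, and therefore so is $H$.
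\end{proof}

\subsection{Outline}
Section~\ref{sec:prelim} collects facts about cube complexes and chains with well-ordered support. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:criterion}. In Section~\ref{sec:analysis} the bound on conformal dimension is turned into a vanishing theorem for relative homology. Section~\ref{sec:HN} deduces Theorem~\ref{thm:HN} from it.

\section{Preliminaries}\label{sec:prelim}

From now on, $G$ is a special hyperbolic group and $X$ is the universal cover of the corresponding cube complex. Let $n=\dim X$, and let $d$ be the edge-path metric on the vertex set $X^0$. Fix $\delta$ such that the Gromov products of vertices satisfy
\begin{equation}\label{eq:hyp}
(y|z)_x\geq\min\{(y|w)_x,(w|z)_x\}-\delta .
\end{equation}

\subsection{Cube complexes}\label{subsec:cubes}

The \emph{carrier} $B_W$ of a hyperplane $W$ is the union of the cubes that $W$ crosses. A \emph{half-space} is the subcomplex formed by the cubes lying on one side of a hyperplane. For a subcomplex $Z$, let $Z^{+0}=Z$, and let $Z^{+(s+1)}$ be the union of the cubes that meet $Z^{+s}$. We use the following facts from~\cite{Ha08,HW08}.

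\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item\label{C1} Carriers are convex. A non-empty convex subcomplex $N$ is contractible, it is an intersection of half-spaces, and each $N^{+s}$ is convex. The nearest point map $p\colon X^0\to N^0$ is $1$-Lipschitz, and $d(y,x)=d(y,p(y))+d(p(y),x)$ for all $x\in N^0$. Two disjoint convex subcomplexes are separated by a hyperplane.
\item\label{C2} The convex hull of a $\lambda$-quasiconvex set of vertices lies in a neighborhood of the set whose radius depends only on $\lambda$ and $X$. A subgroup is quasiconvex if and only if it acts cocompactly on a convex subcomplex.
\item\label{C3} No element of $G$ exchanges the sides of a hyperplane or maps a hyperplane to one that crosses it. The group $G$ embeds in a right-angled Artin group.
\item\label{C4} Quasiconvex subgroups are separable. Consequently, if $K$ acts cocompactly on a convex subcomplex $N$ and $t>0$, there is a finite index subgroup $G_0\geq K$ with $d(gN,N)>t$ for all $g\in G_0\setminus K$.
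\end{enumerate}
The last assertion holds because the elements with $d(gN,N)\leq t$ form finitely many double cosets of $K$.

\begin{lemma}\label{lem:hull}
There is $C$ such that the convex hull of a connected subgraph $\Gamma\subset X$ with $v<\infty$ vertices has at most $Cv$ cubes.
\end{lemma}
\begin{proof}
Fix a vertex $o\in\Gamma$, and let $T$ be the set of vertices on geodesics from $o$ to vertices of $\Gamma$. This set is uniformly quasiconvex, so by \ref{C2} it suffices to bound $|T|$. The construction of visual metrics~\cite[Chapter 7]{GH90} gives $a,c>0$ such that
\[ \sum_{i=1}^k e^{-a(y_{i-1}|y_i)_x}\geq c\,e^{-a(y_0|y_k)_x}\]
for all vertices $x,y_0,\dots,y_k$ with $k\geq1$.

Let $x$ lie on a geodesic from $o$ to $y_0\in\Gamma$, with $d(o,x)>\delta$. Follow an embedded path in $\Gamma$ from $y_0$ towards $o$, and stop at the first vertex $y_k$ with $(o|y_k)_x>\delta$. Since $(o|y_0)_x=0$, inequality~\eqref{eq:hyp} gives $(y_0|y_k)_x\leq\delta$. Therefore
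\[ \sum_{y\in\Gamma,\ (o|y)_x\leq\delta+1}e^{-a\,d(x,y)}\geq c'\]
for a constant $c'>0$. For fixed $y$, the vertices $x$ with $(o|y)_x\leq\delta+1$ lie uniformly close to a geodesic $[o,y]$, so there are boundedly many at each distance from $y$. Summing the inequality over $x$ gives the required bound.
\end{proof}

\subsection{Chains with well-ordered support}

Right-angled Artin groups are bi-orderable~\cite{DT92}, so we can fix a total order on $G$ that is invariant under multiplication on both sides. For $H\leq G$, let $\F_H$ be the Malcev--Neumann skew field of formal series $\sum_{h\in H}a(h)h$ with rational coefficients and well-ordered support.

Choose oriented representatives $\sigma_1,\sigma_2,\dots$ of the finitely many $G$-orbits of cubes, and order the cubes $g\sigma_i$ lexicographically by $(g,i)$. Then $g\sigma$ is strictly increasing in both $g$ and $\sigma$.

\begin{definition}
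An \emph{$H$-chain} is a possibly infinite rational chain of $X$ whose support is well-ordered and is contained in finitely many $H$-orbits of cubes. The \emph{leading cube} $\lead(u)$ of a non-zero $H$-chain $u$ is the least cube in its support.
\end{definition}

The $H$-chains, with the usual boundary map, form the complex $\F_H\otimes_{\Q H}C_*(X;\Q)$. They do not change when $H$ is replaced by a finite index subgroup, and they are all $G$-chains. Their useful feature is that \emph{the restriction of an $H$-chain to any set of cubes is an $H$-chain}. For $0\neq a\in\F_G$ we have $\lead(au)=(\min\supp a)\lead(u)$. This gives the following observation.

\begin{lemma}\label{lem:lead}
Let $L\leq G$, and let $u_1,\dots,u_k$ be $G$-chains whose leading cubes lie in distinct $L$-orbits. If $a_1,\dots,a_k\in\F_L$ are not all zero, then $\sum a_iu_i\neq0$, and its leading cube is the least of the cubes $h\lead(u_i)$ with $h\in\supp a_i$.\qed
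\end{lemma}

\subsection{Comparison with $\ell^2$-chains}

A bi-orderable group $H$ is locally indicable. Its Linnell ring is therefore a Hughes-free skew field~\cite{JLA20}, and by Hughes' uniqueness theorem~\cite{Hu70} it is isomorphic over $\Q H$ to the division closure of $\Q H$ in $\F_H$. Hence the von Neumann rank of a matrix over $\Q H$ equals its rank over $\F_H$, and $\ell^2$-Betti numbers can be computed over $\F_H$. In particular, if $Z$ is a free $H$-complex with contractible components, then
\begin{equation}\label{eq:betti}
\dim_{\F_H}H_2\big(\F_H\otimes_{\Q H}C_*(Z;\Q)\big)=\sum_{Z_0}\btwo(\operatorname{Stab}_H Z_0),
\end{equation}
where $Z_0$ runs over representatives of the $H$-orbits of components.

We call two square-summable chains, or two $G$-chains, \emph{homologous} if they differ by the boundary of a chain of the same kind.

\begin{lemma}\label{lem:transfer}
Let $P,P'\subset X$ be subcomplexes invariant under a finite index subgroup $G_1$. Suppose that every $\ell^2$-chain of degree $k$ with boundary supported in $P$ is homologous to one supported in $P'$. Then the same is true of $G$-chains.
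\end{lemma}
\begin{proof}
Consider the natural maps of finitely generated free $\Q G_1$-modules
\[ C_{k+1}(X)\oplus C_k(P')\xrightarrow{M_2}C_k(X)\xrightarrow{M_1}C_{k-1}(X)/C_{k-1}(P).\]
The hypothesis says that $\ker M_1\subset\operatorname{im}M_2$ on $\ell^2$-chains. It implies that
\[\rk M_2-\rk M_1M_2=\rk C_k(X)-\rk M_1\]
for von Neumann ranks, and hence for ranks over $\F_{G_1}$. Over a skew field this identity is equivalent to $\ker M_1\subset\operatorname{im}M_2$.
\end{proof}

\subsection{Homological isoperimetric inequalities}

We recognize hyperbolicity by a theorem of Kielak and Kropholler; see also~\cite[Section 4]{BKV}.

\begin{theorem}\cite{KK21}\label{thm:KK}
Let $F_2\to F_1\to F_0\to\Q\to0$ be an exact sequence in which the $F_i$ are finitely generated based free $\Q H$-modules. Suppose there is $C$ such that every cycle $z\in F_1$ is the image of some $E\in F_2$ with $|\supp E|\leq C|\supp z|$. Then $H$ is hyperbolic.
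\end{theorem}

\section{Proof of Theorem~\ref{thm:criterion}}\label{sec:criterion}

Let $H$ satisfy the hypotheses of Theorem~\ref{thm:criterion}. Number the $G$-orbits of hyperplanes $1,\dots,m$ and call them \emph{colors}. By \ref{C3}, the hyperplanes crossing a cube have distinct colors, which we call the colors of the cube. Write $\partial=\sum_i\partial_i$, where $\partial_i\sigma$ is the part of $\partial\sigma$ on the two faces parallel to the hyperplane of color $i$, and is zero if $\sigma$ does not have that color. Sorting the terms of $\partial^2=0$ by their colors shows that the maps $\partial_i$ anticommute.

For a set of colors $J$, let $C^J_k$ be the space of $H$-chains supported on the $(k+|J|)$-cubes that have all the colors in $J$. Put $\partial^J=\sum_{i\notin J}\partial_i$.

\begin{lemma}\label{lem:finite}
For every $J$, the space $H_2(C^J_*,\partial^J)$ is finite dimensional over $\F_H$.
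\end{lemma}
\begin{proof}
Let $X_J$ be the disjoint union of the non-empty intersections $\bigcap_{i\in J}W_i$, where $W_i$ is a hyperplane of color $i$, with $X_\emptyset=X$. Hyperplanes can be co-oriented invariantly, so $(C^J_*,\partial^J)$ is the complex $\F_H\otimes_{\Q H}C_*(X_J;\Q)$. The components of $X_J$ are contractible and form finitely many $G$-orbits. Their stabilizers act cocompactly on intersections of carriers, so they are quasiconvex. Now apply~\eqref{eq:betti} and the hypothesis on $H$.
\end{proof}

\begin{proposition}\label{prop:cut}
Let $0\leq j\leq m$. For every $H$-cocompact subcomplex $Y$ there is an $H$-cocompact subcomplex $Y'\supset Y$ with the following property. Let $J$ be a set of colors, and let $A$ be an intersection of half-spaces of colors at most $j$. If $F\in C^J_2$ is supported in $A$ and $\partial^JF$ is supported in $Y$, then
\[F=E+\partial^JB,\]
where $E\in C^J_2$ is supported in $A\cap Y'$ and $B\in C^J_3$ is supported in $A$.
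\end{proposition}
\begin{proof}
We use induction on $j$. If $j=0$ then $A=X$. The chains supported in $Y$ form a finite dimensional $\F_H$-space, so by Lemma~\ref{lem:finite} the space
\[\{F\in C^J_2\colon\partial^JF\text{ is supported in }Y\}\big/\partial^JC^J_3\]
is finite dimensional. Choose representatives of a basis for each $J$, and let $Y'$ be an $H$-cocompact subcomplex containing $Y$ and their supports.

Now let $j\geq1$. Let $Y_1$ be given by the induction hypothesis for $Y$, and let $Y'$ be given by the induction hypothesis for $Y_1$. Write $A=A_0\cap A_1$, where $A_0$ is an intersection of half-spaces of colors less than $j$, and $A_1$ is an intersection of half-spaces of color $j$. Then
\begin{equation}\label{eq:first}
F=E_0+\partial^JB_0,
\end{equation}
with $E_0$ supported in $A_0\cap Y_1$ and $B_0$ supported in $A_0$. Restriction to $A_1$ commutes with $\partial_i$ for $i\neq j$. If $j\in J$, we can therefore restrict~\eqref{eq:first} to $A_1$ and we are done.

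Suppose that $j\notin J$, and put $I=J\cup\{j\}$. Let $\mc S$ be the set of cubes crossed by one of the hyperplanes that define $A_1$, and let $S\in C^I_2$ be the restriction of $B_0$ to $\mc S$. Since $F$ vanishes on $\mc S$, restricting~\eqref{eq:first} to $\mc S$ gives $\partial^IS=-E_0|_{\mc S}$, which is supported in $Y_1$. The induction hypothesis, applied to $I$, gives
\[ S=E_1+\partial^IB_1,\]
with $E_1\in C^I_2$ supported in $A_0\cap Y'$ and $B_1\in C^I_3$ supported in $A_0$.

For $c\in C^I_*$ put $\theta(c)=(\partial_jc)|_{A_1}$. The cubes of $\theta(c)$ do not have color $j$, so $\theta\partial^I=-\partial^J\theta$. A cube that is not in $A_1$ but has a face in $A_1$ belongs to $\mc S$. Hence
\[(\partial^JB_0)|_{A_1}=\partial^J(B_0|_{A_1})+\theta(S).\]
Restricting~\eqref{eq:first} to $A_1$ now yields
\[ F=\big(E_0|_{A_1}+\theta(E_1)\big)+\partial^J\big(B_0|_{A_1}-\theta(B_1)\big),\]
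and both terms have the required supports.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Since $H$ is finitely generated, there is a connected $H$-cocompact subgraph $Y\subset X$. Let $Y'$ be given by Proposition~\ref{prop:cut} with $j=m$. Let $z$ be a finite rational $1$-cycle in $Y$ with connected support, and let $A$ be the convex hull of this support. Then $z=\partial F$ for a finite chain $F$ in $A$. The proposition, with $J=\emptyset$, gives $z=\partial E$ with $E$ supported in $A\cap Y'$. By Lemma~\ref{lem:hull}, $E$ is finite and $|\supp E|\leq C|\supp z|$ for a constant $C$. Adding over the components of the support extends this to all finite $1$-cycles in $Y$.

As $Y$ is connected, its identity map extends to an $H$-equivariant chain map $f\colon C_i(Y';\Q)\to C_i(Y;\Q)$ in degrees $i\leq1$. If $z=\partial E$ as above, then $z=f\partial E$. Theorem~\ref{thm:KK} therefore applies to
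\[ C_2(Y';\Q)\xrightarrow{f\partial}C_1(Y;\Q)\to C_0(Y;\Q)\to\Q\to0.\qedhere\]
\end{proof}

\section{Conformal dimension and relative homology}\label{sec:analysis}

Theorem~\ref{thm:HN} is trivial for elementary groups. For the rest of the article we assume that $G$ is non-elementary and that $\Cdim(\partial G)<4$.

\begin{definition}
A subcomplex of $X$ is \emph{$t$-sparse} if its components are convex and any two of them are at distance greater than $t$. The empty subcomplex is allowed.
\end{definition}

The goal of this section is the following statement.

\begin{theorem}\label{thm:vanish}
There are integers $t,t'$ with the following property. Let $\mc N$ and $\mc B$ be $t$-sparse subcomplexes invariant under a finite index subgroup of $G$. Then every $G$-chain of degree at least $3$ with boundary supported in $\mc N\cup\mc B$ is homologous to a $G$-chain supported in $\mc N\cup\mc B^{+t'}$.
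\end{theorem}

Throughout the section, $C$ and $\epsilon$ denote positive constants that depend only on $G$ and $X$; the value of $C$ may change from line to line. We write $\|\cdot\|$ for the $\ell^2$-norm. For a map $f$ from $X^0$ to a normed space, $\osc(f,y)$ is the largest norm of $f(y)-f(y')$ with $d(y,y')\leq n$. Finitely supported measures carry the $\ell^1$-norm.

\subsection{Smoothing the nearest point map}

\begin{lemma}\label{lem:function}
Let $x$ be a vertex, and let $U,V\subset X^0$ be disjoint sets such that $(y|z)_x\leq\delta$ for all $y\in U$ and $z\in V$. There is $f\colon X^0\to[0,1]$, equal to $1$ on $U$ and to $0$ on $V$, such that
\[\sum_y e^{\epsilon d(x,y)}\osc(f,y)^4\leq C.\]
\end{lemma}
\begin{proof}
We follow~\cite{BP03}. By cocompactness we may regard $x$ as fixed; write $|y|=d(x,y)$. Fix an Ahlfors $Q$-regular metric $\varrho$ on $\partial G$, quasisymmetric to a visual metric, with $Q<4$. For each vertex $y$ choose $\xi_y\in\partial G$ with $(\xi_y|y)_x\geq|y|-C$. For a large constant $c$, the shadow
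\[O(y)=\{\xi\in\partial G\colon(\xi|y)_x\geq|y|-c\}\]
contains $\xi_{y'}$ whenever $d(y,y')\leq n$. The shadows are uniformly comparable to visual balls, and those with a given value of $|y|$ have bounded overlap. By quasisymmetry, $O(y)$ contains a $\varrho$-ball of radius comparable to its $\varrho$-diameter $r_y$. Ahlfors regularity then gives $\sum_{|y|=j}r_y^Q\leq C$. A quasisymmetry between bounded uniformly perfect spaces is H\"older, so $r_y\leq Ce^{-a|y|}$ for some $a>0$. Therefore
\begin{equation}\label{eq:shadows}
\sum_{|y|=j}r_y^4\leq Ce^{-a(4-Q)j}.
\end{equation}

There is a constant $R$ such that $(\xi_y|\xi_z)_x$ is uniformly bounded for $y\in U$ and $z\in V$ with $|y|,|z|>R$. The two resulting subsets of $\partial G$ are at $\varrho$-distance at least $1/C$. Choose a $C$-Lipschitz function $u\colon\partial G\to[0,1]$ equal to $1$ on the first and to $0$ on the second. Put $f(y)=u(\xi_y)$ for $|y|>R$, and let $f$ be the indicator function of $U$ for $|y|\leq R$. Then $\osc(f,y)\leq Cr_y$ for $|y|>R+n$, and the lemma follows from~\eqref{eq:shadows}.
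\end{proof}

\begin{lemma}\label{lem:measure}
Let $N$ be a non-empty convex subcomplex with nearest point map $p$. There is a map $y\mapsto\mu_y$ from $X^0$ to probability measures on $N^0$ such that $\mu_y$ is the point mass at $y$ if $y\in N$, the measure $\mu_y$ is always supported within distance $\delta$ of $p(y)$, and for every $x\in N^0$,
\[\sum_{p(y)=x}e^{\epsilon d(x,y)}\osc(\mu,y)^4\leq C.\]
\end{lemma}
\begin{proof}
Let $x\in N^0$, $U=p^{-1}(x)$ and $V=\{z\colon d(p(z),x)>\delta\}$. For $y\in U$ and $z\in V$, \ref{C1} gives $(y|p(z))_x=0$ and $(z|p(z))_x>\delta$. Thus $(y|z)_x\leq\delta$ by~\eqref{eq:hyp}. Let $f_x$ be the function given by Lemma~\ref{lem:function}.

For $y\notin N$, let $\mu_y$ be the normalization of the measure $x\mapsto f_x(y)$ on $N^0$, which has total mass at least $1$. If $d(y,N)>n$ then $\osc(\mu,y)\leq2\sum_{x'}\osc(f_{x'},y)$, where only the vertices $x'$ within distance $\delta+n$ of $p(y)$ contribute. Each fiber of $p$ has boundedly many vertices with $d(y,N)\leq n$. The estimate follows.
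\end{proof}

\subsection{A bounded chain homotopy}

\begin{proposition}\label{prop:homotopy}
For every non-empty convex subcomplex $N$ there are linear maps $T\colon\ell^2C_k(X)\to\ell^2C_{k+1}(X)$, for $k\geq2$, with $\|T\|\leq C$ and the following properties.
\begin{enumerate}
\item If $b$ has degree at least $3$, then $b-\partial Tb-T\partial b$ is supported in $N$.
\item $T$ vanishes on chains supported in $N$, and preserves the chains supported in $N^{+s}$ for each $s$.
\item For each cube $\sigma$, the chain $T\sigma$ is supported within distance $d(\sigma,N)+C$ of $\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $O_*$ and $A_*$ be the ordered and the alternating real chain complexes of the full simplex on $X^0$. By acyclic carriers there are $G$-equivariant chain maps $\iota\colon C_*(X)\to O_*$ and $\pi\colon A_*\to C_*(X)$, equal to the identity on vertices, such that $\iota\sigma$ uses only vertices of $\sigma$ and $\pi[y_0,\dots,y_k]$ is supported in the convex hull of the $y_i$. The composite $C_*(X)\to O_*\to A_*\to C_*(X)$ is the identity, by induction on the degree, since a $k$-cube carries no non-zero $k$-cycle for $k\geq1$.

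Let $p_s$ and $\mu^s$ be the maps of Lemma~\ref{lem:measure} for $N^{+s}$. Extending $[y_0,\dots,y_k]$ multilinearly to measures, we obtain chain maps $\mu^s_*\colon O_*\to A_*$ and prism operators
\[ h_s(y_0,\dots,y_k)=\sum_{i=0}^k(-1)^i\,[\mu^s_{y_0},\dots,\mu^s_{y_i},\mu^{s+1}_{y_i},\dots,\mu^{s+1}_{y_k}]\]
with $\partial h_s+h_s\partial=\mu^{s+1}_*-\mu^s_*$. Put $T_s=\pi h_s\iota$. This map vanishes on $N^{+s}$ and takes values in $N^{+(s+1)}$. So $T=\sum_{s\geq0}T_s$ is defined on finite chains, satisfies (2), and
\[\partial T+T\partial=\mathrm{id}-\pi\mu^0_*\iota .\]
The last term takes values in $N$. Choose a vertex $y_\sigma$ of each cube $\sigma$. Since $p_s=p_sp_{s+1}$, we have $d(p_s(y),p_{s+1}(y))\leq n$. Hence $T_s\sigma$ is supported within distance $C$ of $p_s(y_\sigma)$, which gives (3). It remains to bound $T$ in degrees $k\geq2$, since (1) then follows by continuity.

In each term of $h_s$, subtract $\mu^s_{y_0}$ from the next $i$ entries, and subtract $\mu^{s+1}_{y_i}$ from the last $k-i$ entries. The term is unchanged, and $k$ of its entries are now differences. Since $k\geq2$,
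\[\|T_s\sigma\|\leq C\big(\osc(\mu^s,y_\sigma)+\osc(\mu^{s+1},y_\sigma)\big)^2 .\]
Let $b$ be a finite chain. For a vertex $x\in N^{+s}$, let $\Sigma(s,x)$ be the set of $k$-cubes $\sigma\not\subset N^{+s}$ with $p_s(y_\sigma)=x$, and put $c_{s,x}=\sum_{\sigma\in\Sigma(s,x)}b(\sigma)T_s\sigma$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:measure} give
\[\|c_{s,x}\|^2\leq C\sum_{\sigma\in\Sigma(s,x)}e^{-\epsilon d(y_\sigma,N^{+s})}|b(\sigma)|^2 .\]
The chain $c_{s,x}$ is supported within distance $C$ of $x$. If it is non-zero, then $x$ is within distance $n$ of a vertex outside $N^{+s}$, and for a given $x$ this happens for boundedly many $s$. Thus the supports of the $c_{s,x}$ have bounded overlap, and
\[\|Tb\|^2\leq C\sum_\sigma|b(\sigma)|^2\sum_{s\colon\sigma\not\subset N^{+s}}e^{-\epsilon d(y_\sigma,N^{+s})}\leq C\|b\|^2.\qedhere\]
\end{proof}

\subsection{Sparse subcomplexes}

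\begin{lemma}\label{lem:sparse}
There is $t_0$ such that, if $\mc N$ is $t_0$-sparse, then every $\ell^2$-chain $b$ of degree at least $3$ with boundary supported in $\mc N$ is homologous to one supported in $\mc N$.
\end{lemma}
\begin{proof}
Let $s$ be a large integer and $t_0=2ns$. Let $N_1,N_2,\dots$ be the components of $\mc N$, so the $N_i^{+s}$ are disjoint. Let $T_i$ be the operator of Proposition~\ref{prop:homotopy} for $N_i$, and let $T_0$ be the one for a single vertex.

For $i\geq1$ put $\chi_i(\sigma)=\max\{0,1-j/s\}$, where $j$ is least with $\sigma\subset N_i^{+j}$, and put $\chi_0=1-\sum_{i\geq1}\chi_i$. The values of $\chi_i$ on a cube and on one of its faces differ by at most $1/s$. So the chains $e_i=\partial(\chi_ib)-\chi_i\partial b$ satisfy
\[\sum_{i\geq0}\|e_i\|^2\leq Cs^{-2}\|b\|^2.\]
We have $\chi_0\partial b=0$, and $T_i(\chi_i\partial b)=0$ for $i\geq1$. Hence
\[\chi_ib=\beta_i+\partial T_i(\chi_ib)+T_ie_i,\]
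where $\beta_0=0$ and $\beta_i$ is supported in $N_i$ for $i\geq 1$. For $i\geq1$ all terms are supported in $N_i^{+s}$. Summing over $i$ gives $b=\beta+\partial u+b'$, with $\beta$ supported in $\mc N$, with $\|\beta\|+\|u\|\leq C\|b\|$, and with $\|b'\|\leq C\|b\|/s$. Take $s\geq2C$. Since $\partial b'=\partial b-\partial\beta$ is again supported in $\mc N$, we can repeat the construction with $b'$ and sum the resulting geometric series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
By Lemma~\ref{lem:transfer} it suffices to treat $\ell^2$-chains. Let $t$ be large. We first enclose $\mc N\cup\mc B$ in a single sparse subcomplex.

Let $\Omega$ be the set of vertices that lie in $\mc N$, in $\mc B$, or on a geodesic of length at most $t/3$ from $\mc N$ to $\mc B$. Call such a geodesic a \emph{bridge}. By sparseness, a component of $\mc N$ or $\mc B$ within distance $t/3$ of a bridge contains one of its endpoints, and two bridges within distance $t/3$ start on the same component of $\mc N$. So any two points of $\Omega$ at distance at most $t/3$ are joined inside $\Omega$ by at most three consecutive geodesics. Every geodesic between them therefore lies in the metric $\lambda$-neighborhood $\Omega_\lambda$ of $\Omega$, where $\lambda$ depends only on $\delta$.

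Consider a shortest path in the graph spanned by $\Omega_\lambda$. A subpath of length at most $t/3-2\lambda$ is longer than the distance between its endpoints by at most $4\lambda$, since we can move to $\Omega$, follow a geodesic, and move back. By the local-to-global principle and stability of quasigeodesics~\cite[Chapter 3]{CDP90}, the components of this graph are quasiconvex, with a constant independent of the large number $t$. Points of $\Omega$ in different components are more than $t/3$ apart. By \ref{C2}, for large $t$ the convex hulls of the components form a $t_0$-sparse subcomplex $Z$ with
\[\mc N\cup\mc B\subset Z\subset\mc N^{+r}\cup\mc B^{+(t+r)},\]
where $r$ does not depend on $t$. Fix such a $t$ with $t>2nr$.

Let $b$ be an $\ell^2$-chain of degree at least $3$ with boundary supported in $\mc N\cup\mc B$. By Lemma~\ref{lem:sparse} it is homologous to $b_1+b_2$, with $b_1$ supported in $\mc N^{+r}$ and $b_2$ supported in $\mc B^{+(t+r)}$. The operators of Proposition~\ref{prop:homotopy} for the components of $\mc N$ combine to a bounded operator $T$ on the chains supported in $\mc N^{+r}$. Then $b_1$ is homologous to $T\partial b_1$ plus a chain supported in $\mc N$. The chain $\partial b_1=\partial b-\partial b_2$ is supported in $\mc N\cup\mc B^{+(t+r)}$. By properties (2) and (3), $T\partial b_1$ is supported in $\mc B^{+t'}$ for a constant $t'\geq t+r$.
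\end{proof}

\section{Proof of Theorem~\ref{thm:HN}}\label{sec:HN}

Theorem~\ref{thm:vanish} produces $G$-chains, whereas $\btwo(H)$ is computed with $H$-chains. The main task of this section is to pass from the former to the latter in degree $4$.

Topological dimension is at most Hausdorff dimension, so $\dim\partial G\leq3$, and $\cd(G)\leq4$ by the theorem of Bestvina and Mess~\cite{BM91}. The $\Q G$-module $\partial C_4(X;\Q)$ is therefore projective. Composing $\partial$ with a section gives a $\Q G$-linear map $\Pi\colon C_4(X;\Q)\to C_4(X;\Q)$ such that
\[\partial\,\Pi=\partial\qquad\text{and}\qquad\Pi\,\partial=0 .\]
The map and both identities extend to $G$-chains. Fix $D$ such that $\Pi\sigma$ is supported in $\sigma^{+D}$ for every $4$-cube $\sigma$.

Let $t,t'$ be the constants of Theorem~\ref{thm:vanish}. Let $K$ act cocompactly on the convex subcomplex $N$. By \ref{C4}, choose a finite index subgroup $G_0\geq K$ with $d(gN,N)>t+2nD$ for $g\in G_0\setminus K$, and put $\mc N=G_0N$. For a $G$-chain $u$ of degree $4$, let
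\[\bar u=\text{the restriction of $\Pi u$ to the cubes not contained in $\mc N^{+D}$}.\]
The map $u\mapsto\bar u$ is $\F_{G_0}$-linear. It vanishes on boundaries and on chains supported in $\mc N$.

\begin{proposition}\label{prop:cocompact}
Let $H\leq G_0$, and let $Y$ be an $H$-cocompact subcomplex. If $u$ is a $G$-chain of degree $4$ and $\partial u$ is supported in $\mc N\cup Y$, then $\bar u$ is an $H$-chain.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:cocompact}}

Apply \ref{C4} to the carriers of finitely many hyperplanes representing the $G$-orbits, intersect the resulting subgroups with $G_0$, and take the normal core in $G$. This gives a finite index subgroup $G_1\leq G_0$ such that
\[d(B_{gW},B_W)>t+2nt'\]
for every hyperplane $W$ and every $g\in G_1$ with $gW\neq W$. Replacing $H$ by its finite index subgroup $H\cap G_1$, we assume that $H\leq G_1$.

Let $\mc E$ be the $\F_H$-space of $G$-chains of degree $4$ with boundary supported in $\mc N\cup Y$, and let $\bar{\mc E}=\{\bar u\colon u\in\mc E\}$. Let $\Lambda$ be the set of leading cubes of the non-zero elements of $\bar{\mc E}$. Let $e$ be the number of $H$-orbits of $3$-cubes in $Y$.

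\begin{step}\label{step:max}
The set $\Lambda$ consists of finitely many $H$-orbits. If $\tau$ lies in the support of some element of $\bar{\mc E}$, then the set $\{\lead(v)\colon v\in\bar{\mc E},\ v(\tau)\neq0\}$ has a largest element.
\end{step}
\begin{proof}
If $u\in\mc E$ and $\partial u$ vanishes on $Y$, then $u$ is homologous to a chain supported in $\mc N$, by Theorem~\ref{thm:vanish} with $\mc B$ empty. Thus $\bar u=0$. It follows that $\dim_{\F_H}\bar{\mc E}\leq e$, and by Lemma~\ref{lem:lead} the set $\Lambda$ has at most $e$ orbits.

Choose $v_1,\dots,v_k\in\bar{\mc E}$ whose leading cubes represent these orbits. They span $\bar{\mc E}$, by long division. Indeed, given $v\in\bar{\mc E}$, cancel its leading term with a rational multiple of a translate $hv_i$, and repeat transfinitely. The cancelled cubes increase strictly. So at every stage, including limit stages, the total subtracted is $\sum a_iv_i$ with $a_i\in\F_H$, and the remainder is an element of $\bar{\mc E}$ supported above all the cancelled cubes. The process must end, and it ends with remainder zero.

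If $v=\sum a_iv_i$ and $v(\tau)\neq0$, then $(hv_i)(\tau)\neq0$ for some $i$ and some $h\in\supp a_i$. By Lemma~\ref{lem:lead}, $\lead(v)\leq\lead(hv_i)$. So it suffices to maximize over the translates $hv_i$ that are non-zero at $\tau$. For each $i$, the elements $h^{-1}$ with $h^{-1}\tau\in\supp v_i$ form a well-ordered set. If this set is non-empty, its least element gives the largest such $h$, and hence the largest cube $h\lead(v_i)$.
\end{proof}

Choose a half-space $W^+$ of each hyperplane $W$, in a $G$-invariant way, and let $L_W$ be the stabilizer of $W$ in $H$. A \emph{splitting} of $u\in\mc E$ along $W$ is a decomposition $u=u'+u''$ with $u',u''\in\mc E$ such that $u'-u|_{W^+}$ is supported in $B_W^{+t'}$. The chains that admit a splitting along $W$ form an $\F_{L_W}$-subspace $\mc E_W\subset\mc E$. In what follows, sums over $W$ run over representatives of the $H$-orbits of hyperplanes.

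\begin{step}\label{step:split}
The sum $\sum_W\dim_{\F_{L_W}}(\mc E/\mc E_W)$ is finite.
\end{step}
\begin{proof}
There are finitely many $G_1$-orbits of hyperplanes. We show that each contributes at most $e$. Otherwise there are pairs $(W_i,u_i)$, for $0\leq i\leq e$, such that the $W_i$ lie in one $G_1$-orbit, any two of them are equal or lie in distinct $H$-orbits, and for each $W$ the chains $u_i\in\mc E$ with $W_i=W$ are $\F_{L_W}$-independent modulo $\mc E_W$. The subcomplex $\mc B=G_1B_{W_0}$ is $t$-sparse, and the thickenings $B_W^{+t'}$ of its components are disjoint.

Let $u_i^+$ be the restriction of $u_i$ to $W_i^+$. Its boundary is supported in $Y\cup\mc N\cup B_{W_i}$, so we can write
\[\partial u_i^+=z_i+S_i,\]
with $z_i$ supported in $Y$ and $S_i$ supported in $\mc N\cup B_{W_i}$. The $e+1$ chains $z_i$ lie in an $\F_H$-space of dimension $e$, so there is a non-trivial relation $\sum a_iz_i=0$ over $\F_H$. After renumbering and multiplying on the left by an element of $H$, we may assume that $1\in\supp a_0$.

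The chain $\sum a_iu_i^+$ has boundary $\sum a_iS_i$, which is supported in $\mc N\cup\mc B$. By Theorem~\ref{thm:vanish} there is a $G$-chain $w$ supported in $\mc B^{+t'}$ such that
\begin{equation}\label{eq:w}
\partial w=\sum a_iS_i\quad\text{outside }\mc N.
\end{equation}
Put $W=W_0$. Let $w_0$ be the restriction of $w$ to $B_W^{+t'}$. Let $a_i'$ be the restriction of the series $a_i$ to $L_W$ if $W_i=W$, and let $a_i'=0$ otherwise. Outside $\mc N$, the chain $hS_i$ is supported in $B_{hW_i}$. This carrier meets $B_W^{+t'}$ only if $W_i=W$ and $h\in L_W$. Restricting~\eqref{eq:w} to $B_W^{+t'}$ therefore gives
\[\partial w_0=\sum a_i'S_i\quad\text{outside }\mc N.\]

Now let $u=\sum a_i'u_i$. Since $L_W$ preserves $W^+$, we have $u|_{W^+}=\sum a_i'u_i^+$. Outside $\mc N$, the boundary of $u'=u|_{W^+}-w_0$ equals $\sum a_i'z_i$, which is supported in $Y$. Thus $u'\in\mc E$, and so $u\in\mc E_W$. Since $a_0'\neq0$, this contradicts independence.
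\end{proof}

Call a splitting along $W$ \emph{clean} if $\overline{u'}$ and $\overline{u''}$ both vanish on the cubes of $\Lambda$ contained in $B_W^{+(t'+D)}$.

\begin{step}\label{step:clean}
There is $\rho\geq t'+D$ with the following property. If $\sigma\in\Lambda$ is disjoint from $B_W^{+\rho}$, then $\sigma=\lead(\bar u)$ for some $u\in\mc E$ with a clean splitting along $W$.
\end{step}
\begin{proof}
The chains with a clean splitting form an $\F_{L_W}$-subspace $\mc E'_W\subset\mc E_W$. Splittings can be chosen to depend linearly on $u\in\mc E_W$, and then cleanness imposes two linear conditions for each $L_W$-orbit of cubes of $\Lambda$ in $B_W^{+(t'+D)}$. By Step~\ref{step:max} and local finiteness, the pairs $(W,\sigma)$ with $\sigma\in\Lambda$ and $\sigma\subset B_W^{+(t'+D)}$ form finitely many $H$-orbits. Together with Step~\ref{step:split}, this shows that $\sum_W\dim(\mc E/\mc E'_W)$ is finite.

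Call a pair $(W,\sigma)$ with $\sigma\in\Lambda$ \emph{bad} if $\sigma$ is not the leading cube of any $\bar u$ with $u\in\mc E'_W$. This condition is $H$-invariant. Fix $W$, and take bad cubes $\lead(\bar u_i)$ in distinct $L_W$-orbits. By Lemma~\ref{lem:lead}, every non-trivial $\F_{L_W}$-combination of the $\bar u_i$ has a bad leading cube, so the $u_i$ are independent modulo $\mc E_W'$. Hence there are finitely many $H$-orbits of bad pairs, and $d(\sigma,B_W)$ is bounded on them.
\end{proof}

\begin{step}
Every element of $\bar{\mc E}$ is an $H$-chain.
\end{step}
\begin{proof}
Let $\tau$ lie in the support of an element of $\bar{\mc E}$. By Step~\ref{step:max}, choose $v\in\bar{\mc E}$ with $v(\tau)\neq0$ and with $\sigma=\lead(v)$ as large as possible. We claim that $\sigma^{+(\rho+1)}$ meets $\tau^{+(\rho+1)}$. Since $\Lambda$ has finitely many $H$-orbits, the claim leaves finitely many $H$-orbits for $\tau$, as required.

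If the claim fails, a hyperplane $W$ separates these two convex subcomplexes, and both $\sigma$ and $\tau$ are disjoint from $B_W^{+\rho}$. By Step~\ref{step:clean}, there is $u\in\mc E$ with $\lead(\bar u)=\sigma$ and a clean splitting $u=u'+u''$ along $W$. On the cubes not contained in $B_W^{+(t'+D)}$, each of $\overline{u'}$ and $\overline{u''}$ agrees with $\bar u$ on one side of $W$ and vanishes on the other. Let $v'$ be the one that agrees with $\bar u$ on the side of $\sigma$. Then $v'(\sigma)\neq0$ and $v'(\tau)=0$.

The cube $\lead(v')$ belongs to $\Lambda$. By cleanness it is not contained in $B_W^{+(t'+D)}$, so it lies in the support of $\bar u$. It follows that $\lead(v')=\sigma$. Subtracting a rational multiple of $v'$ from $v$ now increases the leading cube and leaves the coefficient of $\tau$ unchanged. This contradicts the choice of $v$, and completes the proof of Proposition~\ref{prop:cocompact}.
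\end{proof}

\subsection{The inequality}

\begin{proof}[Proof of Theorem~\ref{thm:HN}]
Suppose first that $H\leq G_0$. We show that the inclusion $\mc N\subset X$ is injective on the second homology of $H$-chains. Let $\zeta$ be a $2$-cycle supported in $\mc N$, and suppose that $\zeta=\partial b$ for an $H$-chain $b$. By Theorem~\ref{thm:vanish},
\[b=\beta+\partial u\]
for $G$-chains $\beta$ and $u$, with $\beta$ supported in $\mc N$. By Proposition~\ref{prop:cocompact}, $\bar u$ is an $H$-chain. Since $\partial u=\partial\Pi u$, the $H$-chain
\[b-\partial\bar u=\beta+\partial(\Pi u-\bar u)\]
is supported in $\mc N^{+D}$, and its boundary is $\zeta$. The inclusion $\mc N\subset\mc N^{+D}$ is a bijection on components, and all these components are contractible. It is therefore an equivariant homotopy equivalence, and $\zeta$ bounds an $H$-chain supported in $\mc N$. This proves injectivity.

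The components of $\mc N$ correspond to the cosets $G_0/K$, so~\eqref{eq:betti} gives
\begin{equation}\label{eq:mono}
\sum_{HgK\in H\backslash G_0/K}\btwo(H\cap gKg^{-1})\leq\btwo(H).
\end{equation}

Now let $H\leq G$ be arbitrary. Let $g_1,\dots,g_k$ represent $H\backslash G/G_0$, and put $H_i=g_i^{-1}Hg_i\cap G_0$. The $H$-orbits in $G/K$ lying over $Hg_iG_0$ correspond to the $H_i$-orbits in $G_0/K$, with conjugate stabilizers. Applying~\eqref{eq:mono} to each $H_i$, we obtain
\begin{align*}
\sum_{HgK\in H\backslash G/K}\btwo(H\cap gKg^{-1})&\leq\sum_i\btwo(H_i)\\
&=\sum_i[g_i^{-1}Hg_i:H_i]\,\btwo(H)=[G:G_0]\,\btwo(H).\qedhere
\end{align*}
\end{proof}

\end{document}
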